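\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title[First $L^p$-cohomology and the Singer conjecture]
{The first $L^p$-cohomology and the Singer conjecture for nonpositively curved $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed aspherical manifold of dimension at least four whose fundamental group is CAT(0), hyperbolic or automatic. We use $p$-harmonic functions and a Sobolev inequality on minimal hypersurfaces to show that the first reduced $L^p$-cohomology of $\pi_1(M)$ vanishes for $1<p\leq 2$. This proves the Singer conjecture, and the inequality $\chi(M)\geq|\sign(M)|$, for all such manifolds of dimension four, and in particular for all closed $4$-manifolds of nonpositive curvature.
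\end{abstract}

\maketitle

\section{Introduction}
Throughout, $X$ denotes a simply connected, locally finite simplicial complex, and $G$ denotes an infinite torsion-free group that acts freely and simplicially on $X$ with finitely many orbits of simplices. For $1<p<\infty$ the $p$-summable real cochains on $X$ form a complex
$$0\longrightarrow C^0_{(p)}(X)\longrightarrow C^1_{(p)}(X)\longrightarrow C^2_{(p)}(X)\longrightarrow\cdots.$$
The space of $k$-cocycles modulo the closure of the coboundaries is written $\overline{H}^k_{(p)}(X)$. For $k=1$ it depends only on $G$, and we write $\overline{H}^1_{(p)}(G)$. If $X/G$ is homotopy equivalent to a closed manifold $M$, then the von Neumann dimension of $\overline{H}^k_{(2)}(X)$ is the $L^2$-Betti number $b_k^{(2)}(M)$.

The Singer conjecture asserts that $b^{(2)}_k(M)=0$ for $k\neq n/2$ when $M$ is a closed aspherical $n$-manifold. It was first raised for manifolds of negative or nonpositive curvature, as an approach to Hopf's question on the sign of the Euler characteristic; see \cite[Chapter 11]{Luck} and \cite{KKL}. It holds in dimension two, and in dimension three by \cite{LottLuck} and geometrization. In higher dimensions it is known for locally symmetric spaces \cite{Borel}, for sufficiently pinched negative curvature \cite{DX,JostXin}, and for nonpositively curved K\"ahler manifolds \cite{GromovK,JostZuo,CaoXavier}. In dimension four it is also known for manifolds built from Coxeter groups or from hierarchies \cite{DO,OS}, and for complex surfaces with residually finite fundamental group \cite{ADL}. To our knowledge it has remained open even for $4$-manifolds of strictly negative curvature. Examples of Anderson \cite{Anderson} show that it does not follow from negative curvature of the universal cover alone.

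In this paper we prove the conjecture for every closed $4$-manifold of nonpositive curvature, Riemannian or not (Corollary \ref{singer}). More generally, we show that $\overline{H}^1_{(p)}(\pi_1M)=0$ for $1<p\leq2$ whenever $M$ is a closed aspherical manifold of dimension at least four with combable fundamental group (Theorem \ref{manifold}). Both results come from a vanishing theorem for groups (Theorem \ref{main}), whose hypothesis is a filling inequality. We do not prove the conjecture for arbitrary aspherical $4$-manifolds.

The starting point is the method of Puls \cite{Puls}. He represents a reduced class by a $p$-harmonic function, applies the maximum principle to it, and uses a $d$-dimensional isoperimetric inequality to place functions of finite $p$-energy, up to constants, in $L^{pd/(d-p)}$. We apply the last step on least area hypersurfaces in $X$, rather than on the group. Starting from the level sets of one nonconstant $p$-harmonic function, we obtain uncountably many nested hypersurfaces, along each of which every function of finite energy has a limit. We then show that the group action leaves room for only countably many such limits.

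The use of harmonic functions and minimal hypersurfaces to find nested cuts goes back to the proofs of Stallings' theorem by Gromov (see \cite{Kapovich}) and Dunwoody \cite{Dunwoody}, where the hypersurfaces are compact. Other borrowed ideas are credited where they occur.

\section{Preliminaries}\label{prelim}
Let $V$, $E$ and $T$ be the sets of vertices, edges and triangles of $X$. We give $V$ the graph metric. The distance between two simplices is the Hausdorff distance between their vertex sets, so two faces of one simplex are at distance at most one.

For $f\colon V\to\mathbb{R}$ put
$$\|f\|_D=\Big(\sum_{\{x,y\}\in E}|f(x)-f(y)|^p\Big)^{1/p},$$
and let $D^p$ be the space of functions with $\|f\|_D<\infty$. For a fixed vertex $o$, the norm $\|f\|_D+|f(o)|$ makes $D^p$ a separable Banach space. Truncation shows that the bounded functions are dense in it. The quotient $D^p/\mathbb{R}$, with the norm $\|\cdot\|_D$, is a closed subspace of $\ell^p(E)$. Hence it is reflexive and has separable dual. Since $X$ is simply connected, $\overline{H}^1_{(p)}(G)$ is the quotient of $D^p/\mathbb{R}$ by the closure of the finitely supported functions.

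For an edge $e$, let $f(e)$ be the average of $f$ over its endpoints. For a triangle $\tau$, let $\osc_\tau f=\max_\tau f-\min_\tau f$. If each edge lies in at most $b$ triangles, then
\begin{equation}\label{osc}
\sum_{\tau\in T}(\osc_\tau f)^p\leq b\,\|f\|_D^p .
\end{equation}
Note also that if $f\in D^p$, then the oscillation of $f$ on a ball of fixed radius tends to zero as the center goes to infinity.

A function $h\in D^p$ is {\em $p$-harmonic} if $\sum_{y\sim x}|h(y)-h(x)|^{p-2}(h(y)-h(x))=0$ for every $x\in V$, where terms with $h(y)=h(x)$ are omitted. Our first lemma combines the arguments of \cite[Sections 3 and 6]{Puls}.

\begin{Lem}\label{line}
If $\overline{H}^1_{(p)}(G)\neq0$, then there are a $p$-harmonic function $h$ and a simple edge path $(x_i)_{i\in\mathbb{Z}}$ such that
$$h(x_i)\leq h(x_0)<h(x_1)\leq h(x_j)\qquad\text{for all } i\leq0 \text{ and } j\geq1.$$
\end{Lem}
\begin{proof}
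By reflexivity, a nonzero class has a representative $h$ that minimizes $\|\cdot\|_D$. It is not constant. Varying its value at one vertex shows that it is $p$-harmonic. Choose adjacent vertices with $h(x_0)<h(x_1)$.

Suppose that the component of $x_1$ in the subgraph spanned by $\{h\geq h(x_1)\}$ is finite, and let $x$ maximize $h$ on it. No neighbor of $x$ has a larger value, so by $p$-harmonicity all neighbors have the same value. Repeating this shows that $h$ is constant. Hence the component is infinite, and it contains a simple ray from $x_1$. In the same way $\{h\leq h(x_0)\}$ contains a simple ray from $x_0$.
\end{proof}

We shall also use cochains with coefficients in $\mathbb{F}_2$. These are sets of simplices, addition is symmetric difference, and the coboundary is denoted by $\delta$. Thus for $A\subset V$ the set $\delta A$ consists of the edges with exactly one endpoint in $A$. For $\omega\subset E$ the set $\delta\omega$ consists of the triangles with an odd number of edges in $\omega$. If $\delta\omega=\emptyset$, then $\omega=\delta A$ for some $A$. Convergence of sets means pointwise convergence of characteristic functions, so every sequence of sets has a convergent subsequence. The cardinality of $\omega$ is $|\omega|$.

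Let $d>1$. We say that $X$ satisfies {\em condition $C_d$} if the following two statements hold.
\begin{enumerate}
\item[(a)] If $\omega\subset E$ is finite and $\delta\omega=\emptyset$, then $\omega=\delta B$ for a finite $B\subset V$.
\item[(b)] There is a constant $C$ such that for each $\omega\subset E$ with $\delta\omega$ finite, there is a finite $\eta\subset E$ with $\delta\eta=\delta\omega$ and $|\eta|^{(d-1)/d}\leq C|\delta\omega|$.
\end{enumerate}
Statement (a) says that $G$ has one end. When $X$ is a contractible manifold, (b) is Poincar\'e dual to a filling inequality for cycles of codimension two.

In Sections \ref{minimalsec}, \ref{rigidsec} and \ref{vanishsec} we assume that $X$ satisfies condition $C_d$ and that $1<p<d$, and we put $q=pd/(d-p)$.

\section{Minimal cochains and a Sobolev inequality}\label{minimalsec}
In this section we show that a function in $D^p$ which is nearly constant on the boundary of a least area hypersurface is nearly constant on most of it.

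Call $\omega\subset E$ {\em minimal} if $|\omega\cap\delta B|\leq|\delta B\setminus\omega|$ for every finite $B\subset V$. Subsets of minimal sets are minimal, and so are limits of minimal sets. By (a), a finite set is minimal if and only if it has the least cardinality among finite sets with the same coboundary.

Two edges of $\omega$ are {\em adjacent} if they lie in a common triangle, and the {\em components} of $\omega$ are defined by this relation. The {\em rim} of $\omega$ is the set of edges of $\omega$ that lie in a triangle of $\delta\omega$.

\begin{Lem}\label{iso}
Let $\omega$ be minimal. Then $|\eta|^{(d-1)/d}\leq C|\delta\eta|$ for every finite $\eta\subset\omega$. Every finite component of $\omega$ meets the rim of $\omega$.
\end{Lem}
\begin{proof}
The set $\eta$ is finite and minimal, so the inequality follows from (b). If $\eta$ is a finite component, then $\delta\eta\subset\delta\omega$, and $\delta\eta\neq\emptyset$ by the inequality.
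\end{proof}

The next proof follows the classical passage from isoperimetric to Sobolev inequalities, as in \cite[Section 5]{Puls}. What matters for us is that the constant does not depend on $\omega$.

\begin{prop}\label{sobolev}
There is a constant $K$ with the following property. Let $\omega$ be minimal, and let $f\in D^p$, $a\in\mathbb{R}$ and $\kappa>0$. Suppose that $|f(e)-a|\leq\kappa$ for all $e$ in the rim of $\omega$ and for all but finitely many $e\in\omega$. Then
$$\sum_{e\in\omega}\big(|f(e)-a|-\kappa\big)_+^q\leq K^q\|f\|_D^q .$$
\end{prop}
\begin{proof}
Let $v\colon\omega\to[0,\infty)$ be finitely supported and zero on the rim, and put $\eta_s=\{v>s\}$ for $s>0$. A triangle of $\delta\eta_s$ contains an edge of $\eta_s$, so it is not in $\delta\omega$. It therefore has exactly two edges in $\omega$, and exactly one of them is in $\eta_s$. By Minkowski's inequality and Lemma \ref{iso},
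$$\|v\|_{d/(d-1)}\leq\int_0^\infty|\eta_s|^{(d-1)/d}\,ds\leq C\sum_{e\sim e'}|v(e)-v(e')|,$$
where the sum is over adjacent pairs in $\omega$.

Put $u=(|f-a|-\kappa)_+$ on $\omega$ and $\lambda=q(d-1)/d$. Then $\lambda>1$ and $(\lambda-1)p/(p-1)=q$. Take $v=u^\lambda$. The mean value theorem and H\"older's inequality give
\begin{equation*}
\begin{split}
\|u\|_q^\lambda&\leq C\lambda\sum_{e\sim e'}\big(u(e)^{\lambda-1}+u(e')^{\lambda-1}\big)|u(e)-u(e')|\\
&\leq C'\|u\|_q^{\lambda-1}\Big(\sum_{e\sim e'}|u(e)-u(e')|^p\Big)^{1/p},
\end{split}
\end{equation*}
where $C'$ depends only on $C,b,p$ and $d$. If $e$ and $e'$ lie in $\tau$, then $|u(e)-u(e')|\leq\osc_\tau f$. The proposition now follows from \eqref{osc}.
\end{proof}

\begin{Cor}\label{maxprin}
For $f\in D^p$ and $\kappa>0$ there is a finite set $F(f,\kappa)\subset E$ such that, for all $\omega$ and $a$ as in Proposition \ref{sobolev}, we have $|f-a|\leq3\kappa$ on $\omega\setminus F(f,\kappa)$.
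\end{Cor}
\begin{proof}
Choose an integer $m>(K\|f\|_D/\kappa)^q$. Choose $F(f,\kappa)$ so that $|f(e')-f(e)|\leq\kappa$ whenever $e\notin F(f,\kappa)$ and $\dist(e,e')\leq m$. Suppose that $e\in\omega\setminus F(f,\kappa)$ and $|f(e)-a|>3\kappa$. Then $|f-a|>2\kappa$ on all edges within distance $m$ of $e$, and so none of these is in the rim. By Lemma \ref{iso} the component of $e$ is infinite or meets the rim. In either case it contains at least $m$ edges within distance $m$ of $e$. This contradicts Proposition \ref{sobolev}.
\end{proof}

\section{Rigid cuts and $p$-harmonic functions}\label{rigidsec}
In this section we use a nonconstant $p$-harmonic function to construct a large nested family of subsets of $V$.

A {\em cut} is a nonempty proper subset $A$ of $V$, and $A^c$ is its complement. If $\delta A$ is minimal, then all of its components are infinite by Lemma \ref{iso}. We call the cut $A$ {\em rigid} if $\delta A$ is minimal and, for each $f\in D^p$, the numbers $f(e)$ have a finite limit $c_A(f)$ as $e$ goes to infinity in $\delta A$. The values of $f$ at the endpoints of $e$ then have the same limit. The linear functional $c_A$ is the {\em value} of $A$. For hyperbolic groups, subsets of the boundary on which all continuous $L^p$-cohomology classes are constant were studied by Bourdon and Kleiner \cite{BK}; rigid cuts play a similar role here.

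If $A$ is rigid, then letting $\kappa\to0$ in Proposition \ref{sobolev} gives
\begin{equation}\label{rigidineq}
\sum_{e\in\delta A}|f(e)-c_A(f)|^q\leq K^q\|f\|_D^q\qquad(f\in D^p).
\end{equation}
So $c_A$ is continuous, and $c_A(1)=1$. The difference of two values is therefore in the dual of $D^p/\mathbb{R}$, and the dual norm $\|c_A-c_B\|$ makes the set of values a separable metric space. The group $G$ acts on this space by isometries, with $gc_A=c_{gA}$.

\begin{Lem}\label{closed}
If rigid cuts $A_k$ converge to a cut $A$, then $A$ is rigid and $c_{A_k}(f)\to c_A(f)$ for each $f\in D^p$.
\end{Lem}
\begin{proof}
The set $\delta A$ is minimal, and hence infinite. An edge of $\delta A$ lies in $\delta A_k$ for large $k$, so the sequence $c_{A_k}(f)$ is bounded by \eqref{rigidineq}. If $a$ is any of its limit points, then $f-a\in\ell^q(\delta A)$ by Fatou's lemma. Thus $f$ tends to $a$ along $\delta A$, and this also determines $a$.
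\end{proof}

\begin{Lem}\label{fixed}
An element $g\neq1$ of $G$ fixes at most one value.
\end{Lem}
\begin{proof}
Suppose that $g$ fixes $c_A$ and $c_B$. Take $e\in\delta A$, $e'\in\delta B$ and $f\in D^p$. The edges $g^ne$ go to infinity, and $g^ne$ lies in the coboundary of the rigid cut $g^nA$, whose value is $c_A$. Corollary \ref{maxprin} gives $f(g^ne)\to c_A(f)$. Likewise $f(g^ne')\to c_B(f)$. Since $\dist(g^ne,g^ne')$ is constant, the two limits agree.
\end{proof}

We say that a set of edges lies {\em almost in} $A$ if all but finitely many of them have both endpoints in $A$.

\begin{Lem}\label{sides}
Let $A$, $B$ and $B'$ be rigid cuts.
\begin{enumerate}
\item[(i)] If $c_A\neq c_B$, then $\delta B$ lies almost in $A$ or almost in $A^c$. In particular $\delta A\cap\delta B$ is finite.
\item[(ii)] If $B\subset A\subset B'$ and $c_B=c_{B'}$, then $c_A=c_B$.
\end{enumerate}
\end{Lem}
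\begin{proof}
Suppose that $c_A(f)\neq c_B(f)$. Let $\varphi\colon\mathbb{R}\to[0,1]$ be a Lipschitz function that equals $0$ near $c_A(f)$ and $1$ near $c_B(f)$. Then $\varphi\circ f$ equals $0$ at the endpoints of all but finitely many edges of $\delta A$, and equals $1$ at the endpoints of all but finitely many edges of $\delta B$. Hence $\delta A\cap\delta B$ is finite, and $u=1_A\cdot(\varphi\circ f)$ belongs to $D^p$.

For all but finitely many $e\in\delta B$, either both endpoints are in $A$ and $u(e)=1$, or both are in $A^c$ and $u(e)=0$. Since $u$ has a limit along $\delta B$, we obtain (i), and the side is determined by $c_B(u)$.

If $c_{B'}=c_B$, the same function $u$ shows that $\delta B'$ lies almost in the same side as $\delta B$. In the situation of (ii) this is impossible, because every edge of $\delta B$ meets $A$ and every edge of $\delta B'$ meets $A^c$.
\end{proof}

Minimal sets with the same behavior at infinity need not be unique. We break ties with a lexicographic order, a device due to Bergman \cite{Bergman}. If $A$ and $A'$ differ by a finite set and $r\geq1$, put
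$$\Delta_r(A',A)=\sum_{\dist(x,y)=r}\big(|1_{A'}(x)-1_{A'}(y)|-|1_A(x)-1_A(y)|\big).$$
The sum is over unordered pairs of vertices and has finitely many nonzero terms. Regard $\Delta=(\Delta_1,\Delta_2,\dots)$ as an element of the lexicographically ordered group of integer sequences. A {\em leaf} is a rigid cut $A$ such that $\Delta(A+B,A)\geq0$ for all finite $B\subset V$. Complements and translates of leaves are leaves.

\begin{Lem}\label{nested}
If $A$ and $B$ are leaves with different values, then one of $A\cap B$, $A\cap B^c$, $A^c\cap B$ and $A^c\cap B^c$ is empty.
\end{Lem}
\begin{proof}
By Lemma \ref{sides}, after taking complements we may assume that $\delta B$ lies almost in $A^c$ and $\delta A$ lies almost in $B^c$. Then $A^c\cap B^c$ is infinite and $\delta(A\cap B)$ is finite. By (a) the set $A\cap B$ is finite. Checking each pair of vertices gives
$$\Delta_r(A\setminus B,A)+\Delta_r(B\setminus A,B)=-2n_r,$$
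where $n_r$ is the number of pairs at distance $r$ with one vertex in $A\cap B$ and the other in $A^c\cap B^c$. If $A\cap B\neq\emptyset$, then the sequence $(-2n_r)$ is negative. This is impossible for two leaves.
\end{proof}

We now come to the construction. The hypothesis $p\leq2$ is used only here. It ensures that generic level sets of two functions in $D^p$ meet in a compact set.

\begin{Thm}\label{many}
If $p\leq2$ and $\overline{H}^1_{(p)}(G)\neq0$, then the leaves have uncountably many values.
\end{Thm}
\begin{proof}
Take $h$ and $(x_i)$ from Lemma \ref{line}. Let $\gamma$ be the set of edges of the path, and let $e_0=\{x_0,x_1\}$. Choose a dense sequence $f_1,f_2,\dots$ of bounded functions in $D^p$. Let $T_t$ be the set of triangles with $\min_\tau h\leq t<\max_\tau h$. Since $p\leq2$, it follows from \eqref{osc} and the Cauchy--Schwarz inequality that
$$\int_{\mathbb{R}}\sum_{\tau\in T_t}\osc_\tau f_j\,dt=\sum_{\tau\in T}(\osc_\tau h)(\osc_\tau f_j)<\infty .$$
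So for almost every $t$ in the interval $(h(x_0),h(x_1))$ we have
\begin{equation}\label{generic}
\sum_{\tau\in T_t}\osc_\tau f_j<\infty\qquad\text{for all }j.
\end{equation}
Fix such a $t$. It suffices to find a leaf $A$ with $c_A(h)=t$. Put $W=\delta\{h>t\}$, so that $W\cap\gamma=\{e_0\}$. Choose $\kappa>0$ with $3\kappa<\min(t-h(x_0),h(x_1)-t)$, and put $F_0=F(h,\kappa)\cup\{e_0\}$.

We first cut $W$ into pieces with finite coboundary. Fix an integer $N>1/\kappa$. By \eqref{generic}, for almost every $s$ only finitely many $\tau\in T_t$ satisfy $\min_\tau f_j\leq s\leq\max_\tau f_j$. For each $j\leq N$, use finitely many such numbers $s$ to divide an interval containing the range of $f_j$ into half-open intervals of length at most $1/N$.

Choose a finite set $F\subset E$ that contains all edges within distance $N$ of $e_0$, and all edges of each triangle on which one of $h,f_1,\dots,f_N$ oscillates by more than $1/N$. Partition $W\setminus F$ into finitely many sets $U_i$ according to the intervals that contain $f_1(e),\dots,f_N(e)$. A triangle of $\delta U_i$ belongs to $T_t$ and has two edges in $W$. One of them is in $U_i$, and the other is in $F$ or in another piece. Hence $\delta U_i$ is finite.

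By (b) there are finite minimal sets $\eta_i$ with $\delta\eta_i=\delta U_i$. The finite set $(W\cap F)+\sum_i\eta_i$ has coboundary $\delta W=\emptyset$. By (a) it is the coboundary of a finite set of vertices, so it contains an even number of edges of $\gamma$. Since $W\cap F\cap\gamma=\{e_0\}$, some $\eta_i$ contains an odd number of edges of $\gamma$. Call this set $\omega_N$. The corresponding $U_i$ is nonempty, and we let $a_{j,N}$ be the value of $f_j$ at one of its edges.

Every triangle of $\delta\omega_N$ contains an edge of $U_i$. So on the rim of $\omega_N$ we have $|h-t|\leq1/N$, and $|f_j-a_{j,N}|\leq2/N$ for $j\leq N$. Proposition \ref{sobolev} gives
\begin{equation}\label{caps}
\sum_{e\in\omega_N}\big(|f_j(e)-a_{j,N}|-2/N\big)_+^q\leq K^q\|f_j\|_D^q\qquad(j\leq N),
\end{equation}
and the same inequality with $h$ and $t$ in place of $f_j$ and $a_{j,N}$. Moreover $\omega_N\cap\gamma\subset F_0$ by Corollary \ref{maxprin}, since $|h-t|>3\kappa$ on $\gamma\setminus\{e_0\}$.

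Now let $N\to\infty$ along a subsequence for which $\omega_N\to\omega$ and $a_{j,N}\to a_j$ for every $j$. The set $\omega$ is minimal, and it contains a finite odd number of edges of $\gamma$. The triangles of $\delta\omega_N$ go to infinity, so $\omega=\delta A_0$ for a cut $A_0$. By \eqref{caps} and Fatou's lemma,
$$\|f_j-a_j\|_{\ell^q(\omega)}\leq K\|f_j\|_D\quad\text{for all }j,\qquad h-t\in\ell^q(\omega).$$
Given $f\in D^p$, take a subsequence of $(f_j)$ that converges to $f$. Evaluation at one edge of $\omega$ shows that the corresponding $a_j$ are bounded. Another application of Fatou's lemma gives $f-a\in\ell^q(\omega)$ for some $a$. Thus $A_0$ is rigid and $c_{A_0}(h)=t$.

It remains to replace $A_0$ by a leaf. For $R\geq1$, let $A_R$ minimize $\Delta(\,\cdot\,,A_0)$ among the finitely many sets that agree with $A_0$ outside the ball of radius $R$ about $x_0$. Since $\delta A_0$ is minimal, $\Delta_1(A_R,A_0)=0$. Hence $\Delta_1(A',A_R)=\Delta_1(A',A_0)\geq0$ for every finite modification $A'$ of $A_0$, and so $\delta A_R$ is minimal. Therefore $A_R$ is rigid, with the same value as $A_0$.

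The set $\delta A_R$ still contains an odd number of edges of $\gamma$, and they lie in $F_0$ by Corollary \ref{maxprin}. So a subsequence of $(A_R)$ converges to a cut $A$. By Lemma \ref{closed} it is rigid and $c_A(h)=t$. Suppose that $\Delta(A+B,A)<0$ for some finite $B$. This inequality is witnessed by finitely many coordinates, and these depend on finitely many vertices. So it also holds with $A_R$ in place of $A$, for large $R$ in the subsequence. This contradicts the choice of $A_R$. Hence $A$ is a leaf.
\end{proof}

\section{A vanishing theorem}\label{vanishsec}
In this section we show that the leaves have only countably many values. The reason is that the leaves crossing one side of a triangle are linearly ordered, and they divide between the other two sides at a single place in this order. Up to the action of $G$ there are finitely many such places. The same finiteness of singularities underlies the Rips theory of actions on real trees \cite{BF}, although we use no results from that theory.

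By Lemma \ref{fixed}, only countably many values have a nontrivial stabilizer. From each $G$-orbit of values of leaves with trivial stabilizer, choose one value and one leaf with that value. Let $\mathcal{F}$ consist of all translates of the chosen leaves and of their complements. Two members of $\mathcal{F}$ have the same value only if they are equal or complementary. By Lemma \ref{nested}, for any vertices $x$ and $y$, the members of $\mathcal{F}$ that contain $x$ but not $y$ are linearly ordered by inclusion.

Let $\tau=(x,z,y)$ be an ordered triangle. A pair of sets $A\subset B$ {\em splits at} $\tau$ if $x\in A$, $z\in B\setminus A$ and $y\notin B$. Let $S(A,B)$ be the set of triangles at which the pair splits for some ordering. Since $\delta A\cap\delta B$ is the set of edges from $A$ to $B^c$, we have
\begin{equation}\label{split}
S(A,B)=\delta(\delta A\cap\delta B).
\end{equation}
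Put
$$\mathcal{F}^-(\tau)=\{A\in\mathcal{F}\mid A\cap\tau=\{x\}\},\qquad
\mathcal{F}^+(\tau)=\{B\in\mathcal{F}\mid B\cap\tau=\{x,z\}\}.$$
These are chains, and each member of the first is contained in each member of the second.

If $\mathcal{F}^-(\tau)$ is nonempty, then its union $P_0(\tau)$ is the limit of an increasing sequence of its members, because $V$ is countable. So $P_0(\tau)$ is a rigid cut by Lemma \ref{closed}. We call the values of the cuts $P_0(\tau)$ {\em singular}. They form a countable $G$-invariant set. Let $\mathcal{F}_0$ be the set of members of $\mathcal{F}$ whose value is not singular, and define
$$P(\tau)=\bigcup\big(\mathcal{F}_0\cap\mathcal{F}^-(\tau)\big),\qquad
Q(\tau)=\bigcap\big(\mathcal{F}_0\cap\mathcal{F}^+(\tau)\big).$$
Observe that $P(g\tau)=gP(\tau)$ and $Q(g\tau)=gQ(\tau)$.

\begin{Lem}\label{model}
Let $A_k\subset B_k$ be members of $\mathcal{F}_0$ such that each pair $(A_k,B_k)$ splits at the ordered triangle $\tau$. If $\|c_{A_k}-c_{B_k}\|\to0$, then $A_k\to P(\tau)$ and $B_k\to Q(\tau)$.
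\end{Lem}
\begin{proof}
By compactness we may assume that $A_k\to A$ and $B_k\to B$. By Lemma \ref{closed}, these are rigid cuts with a common value $c$. We have $A\subset P_0(\tau)\subset B$, so $c$ is singular by Lemma \ref{sides}(ii). The same lemma then shows that no $A'\in\mathcal{F}_0$ satisfies $A\subset A'\subset B$.

Clearly $A\subset P(\tau)$. If the inclusion is proper, then some $A'\in\mathcal{F}_0\cap\mathcal{F}^-(\tau)$ contains a vertex outside $A$. For large $k$ this vertex is outside $A_k$, and so $A_k\subset A'\subset B_k$. Hence $A\subset A'\subset B$, a contradiction. Similarly $Q(\tau)\subset B$, and a member of $\mathcal{F}_0\cap\mathcal{F}^+(\tau)$ that missed a vertex of $B$ would lie between $A$ and $B$.
\end{proof}

\begin{prop}\label{few}
The leaves have only countably many values.
\end{prop}
\begin{proof}
Suppose not. Then $\mathcal{F}_0$ is uncountable. The pairs $(A,c_A)$ with $A\in\mathcal{F}_0$ form an uncountable subset of a separable metrizable space, so one of them is not isolated in this subset. Thus there are $A$ and $B_k\neq A$ in $\mathcal{F}_0$ with
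$$B_k\to A\qquad\text{and}\qquad\|c_{B_k}-c_A\|\to0 .$$
Fix $e\in\delta A$. For large $k$ the sets $A$ and $B_k$ agree at the endpoints of $e$, so they are comparable and have different values. After passing to a subsequence, and to complements if necessary, we may assume that $A\subset B_k$ for all $k$. The set $\Omega_k=\delta A\cap\delta B_k$ contains $e$, and it is finite by Lemma \ref{sides}(i). Hence $S(A,B_k)=\delta\Omega_k$ is finite.

By a {\em limit pair} we mean a limit of pairs $(g_jA,g_jB_{k_j})$ with $g_j\in G$ and $k_j\to\infty$. The set of limit pairs is $G$-invariant. Since $G$ acts isometrically on values, Lemma \ref{model} shows that
\begin{equation}\label{unique}
\text{a limit pair that splits at an ordered triangle $\tau$ equals }(P(\tau),Q(\tau)).
\end{equation}

We claim that no limit pair splits at both $\tau$ and $g\tau$, where $\tau$ is an ordered triangle and $g\neq1$. Suppose that one does. Then there is $k_0$ such that, for $k\geq k_0$, every translate of $(A,B_k)$ that splits at $\tau$ also splits at $g\tau$. Indeed, otherwise we would obtain a second limit pair that splits at $\tau$ but not at $g\tau$, contrary to \eqref{unique}.

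Choose $k\geq k_0$ and a translate $(A',B')$ of $(A,B_k)$ that splits at $\tau$. It splits at $g\tau$, so $(g^{-1}A',g^{-1}B')$ splits at $\tau$, and hence at $g\tau$. Thus $(A',B')$ splits at $g^2\tau$, and by induction at $g^n\tau$ for all $n\geq0$. Since $g$ has infinite order, this contradicts the finiteness of $S(A,B_k)$. The claim is proved.

It follows that $S(P,Q)$ is finite for every limit pair $(P,Q)$. By \eqref{unique}, the limit pairs with $S(P,Q)\neq\emptyset$ form finitely many $G$-orbits. By \eqref{split} and (b), there are therefore positive integers $r_0$ and $m_0$ such that each $S(P,Q)$ has diameter at most $r_0$ and is the coboundary of a set of at most $m_0$ edges. Put
$$r_1=r_0+2,\qquad r=2m_0r_1+2 .$$

For all large $k$ and every $\tau\in S(A,B_k)$, some limit pair $(P,Q)$ agrees with $(A,B_k)$ on all triangles within distance $r$ of $\tau$. Otherwise we could translate a sequence of counterexamples so that $\tau$ lies in a fixed finite set, and a convergent subsequence would give a contradiction. For such a limit pair, the triangles of $S(A,B_k)$ within distance $r$ of $\tau$ are exactly those of $S(P,Q)$. Consequently $S(A,B_k)$ is partitioned into {\em clusters} with these properties:
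\begin{enumerate}
\item[(1)] each cluster has diameter at most $r_0$;
\item[(2)] each cluster is the coboundary of a set of at most $m_0$ edges;
\item[(3)] triangles in different clusters are more than $r$ apart.
\end{enumerate}

Let $\eta_k$ be the set of edges that can be joined to $e$ by a sequence in $\Omega_k$ with consecutive distances at most $r_1$. The component of $e$ in $\delta A$ is infinite and $B_k\to A$, so $|\eta_k|\to\infty$. The set $\delta\eta_k$ consists of the triangles of $S(A,B_k)$ whose unique edge in $\Omega_k$ belongs to $\eta_k$. By (1) it is a union of clusters, say $n_k$ of them. Now $\eta_k$ is a finite subset of $\delta A$, so it is minimal, and (2) gives
\begin{equation}\label{upper}
|\eta_k|\leq m_0n_k .
\end{equation}
In particular $n_k\geq2$ for large $k$.

Choose an edge $e_i\in\eta_k$ in a triangle of each of these $n_k$ clusters. By (3) the edges $e_i$ are more than $2m_0r_1$ apart, so the balls of radius $m_0r_1$ about them are disjoint. Each $e_i$ is joined to another one by a sequence in $\eta_k$ with steps of length at most $r_1$. Hence each of these balls contains at least $m_0+1$ edges of $\eta_k$. This gives $|\eta_k|\geq(m_0+1)n_k$, which contradicts \eqref{upper}.
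\end{proof}

Theorem \ref{many} and Proposition \ref{few} together prove the following.

\begin{Thm}\label{main}
Let $G$ be an infinite torsion-free group that acts freely and cocompactly on a simply connected simplicial complex satisfying condition $C_d$. If $1<p\leq2$ and $p<d$, then $\overline{H}^1_{(p)}(G)=0$. In particular, if $d>2$, then the first $L^2$-Betti number of $G$ is zero.
\end{Thm}

\section{Aspherical manifolds and $L^2$-cohomology}
In this section we verify condition $C_d$ for aspherical manifolds. Let $M$ be a closed aspherical topological $n$-manifold. It has the homotopy type of a finite simplicial complex \cite{West}. We take $X$ to be the universal cover of this complex and $G=\pi_1(M)$. Then $X$ is contractible and $G$ is torsion-free. All chains are finite and have coefficients in $\mathbb{F}_2$.

\begin{Lem}\label{duality}
Let $n\geq3$ and $d>1$. Suppose that there is a constant $C$ such that every $(n-2)$-cycle $z$ in $X$ bounds a chain $w$ with $|w|\leq C|z|^{d/(d-1)}$. Then $X$ satisfies condition $C_d$.
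\end{Lem}
\begin{proof}
Let $C_c^*$ be the complex of finite $\mathbb{F}_2$-cochains on $X$, and let $C_*$ be the chain complex. By Poincar\'e duality, $C_c^*$ and $C_{n-*}$ are chain homotopy equivalent over $\mathbb{F}_2G$. So there are equivariant chain maps $\alpha\colon C_c^*\to C_{n-*}$ and $\beta\colon C_{n-*}\to C_c^*$, and an equivariant homotopy $H$, with $\beta\alpha+\mathrm{id}=\delta H+H\delta$. There are finitely many orbits of simplices, so each of these maps increases cardinality by at most a constant factor.

Statement (a) holds because $H^1_c(X;\mathbb{F}_2)\cong H_{n-1}(X;\mathbb{F}_2)=0$. If $\sigma=\delta\omega$ is finite, then $\alpha\sigma$ is an $(n-2)$-cycle. Write $\alpha\sigma=\partial w$ with $w$ as in the hypothesis. Then $\sigma=\delta(\beta w+H\sigma)$, and $|\beta w+H\sigma|\leq C'|\sigma|^{d/(d-1)}$. This is (b).
\end{proof}

We call $G$ {\em combable} if there are a constant $L$ and maps $\varphi_t\colon V\to V$, for $t=0,1,2,\dots$, such that for all $x,y\in V$
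\begin{gather*}
\varphi_0(x)=o,\qquad\varphi_t(x)=x\ \text{ for }t\geq L\dist(o,x)+L,\\
\dist(\varphi_t(x),\varphi_{t+1}(x))\leq L,\qquad\dist(\varphi_t(x),\varphi_t(y))\leq L\dist(x,y)+L .
\end{gather*}
This property is invariant under quasi-isometry. It holds for CAT(0) groups and hyperbolic groups, by following geodesics from a base point, and it holds for automatic groups \cite{ECHLPT}.

The next two results are known in various forms. The first is the cone inequality of \cite[Chapter 10]{ECHLPT}. The second is the argument of Gromov \cite{GromovF} and Wenger \cite{Wenger}; see also \cite{BD}. We give proofs because we need simplicial chains modulo two.

\begin{Lem}\label{cone}
If $G$ is combable, then there is a constant $C$ such that the following hold for every cycle $z$ of positive dimension.
\begin{enumerate}
\item[(i)] If $z$ lies within distance $r\geq1$ of a vertex $v$, then $z$ bounds a chain of cardinality at most $Cr|z|$ that lies within distance $Cr$ of $v$.
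\item[(ii)] The cycle $z$ bounds a chain of cardinality at most $C|z|^2$ that lies within distance $C|z|$ of $z$.
\end{enumerate}
\end{Lem}
\begin{proof}
After a translation, $v$ is within a bounded distance of $o$. Choose an integer $m$, at most a constant multiple of $r$, such that $\varphi_m$ fixes the vertices of $z$. Since $X$ is contractible and cocompact, each reduced cycle in a ball of given radius bounds in a concentric ball of uniformly bounded radius.

By induction on dimension we can therefore extend each $\varphi_t$ to a chain map $\Phi_t$, and construct chain homotopies $H_t$ from $\Phi_t$ to $\Phi_{t+1}$, so that $\Phi_t\sigma$ and $H_t\sigma$ lie within a uniformly bounded distance of $\varphi_t(x)$ for every vertex $x$ of a simplex $\sigma$. We may take $\Phi_0$ to be zero in positive dimensions, and $\Phi_m$ to be the identity on the simplices of $z$ and their faces. The chains $H_t\sigma$ have uniformly bounded cardinality. So $\sum_{t<m}H_tz$ is the chain required in (i).

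For (ii), divide $z$ according to the connected components of its support. Each part $z'$ is a cycle that lies within distance $|z'|$ of any of its vertices. Apply (i) to each part and enlarge $C$.
\end{proof}

\begin{prop}\label{filling}
Let $G$ be combable and let $k\geq2$. There is a constant $C_1$ such that every $k$-cycle $z$ in $X$ bounds a chain of cardinality at most $C_1|z|^{3/2}$.
\end{prop}
\begin{proof}
We use induction on $|z|$, the empty cycle being trivial. With $C$ as in Lemma \ref{cone}, fix $0<\epsilon\leq1$ such that $C(k+1)^2\epsilon^2\leq1/2$. Let $v$ be a vertex of $z$. For each integer $r\geq0$, let $z_r$ consist of the simplices of $z$ that have a vertex within distance $r$ of $v$, and put $m_r=|z_r|\geq1$. Each simplex of $\partial z_r$ is a face of a simplex of $z_{r+1}\setminus z_r$. Hence $|\partial z_r|\leq(k+1)(m_{r+1}-m_r)$.

Let $r$ be the least integer with $m_{r+1}-m_r\leq\epsilon\sqrt{m_r}$, and put $m=m_r$. For $s<r$ we have $\sqrt{m_{s+1}}\geq\sqrt{m_s}+\epsilon/3$, so $r\leq3\sqrt{m}/\epsilon$. The cycle $\partial z_r$ has dimension $k-1\geq1$ and cardinality at most $(k+1)\epsilon\sqrt{m}$. By Lemma \ref{cone}(ii) it bounds a chain $w$ with $|w|\leq m/2$ that lies within a constant multiple of $\sqrt m$ of $v$.

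By Lemma \ref{cone}(i), the cycle $z_r+w$ bounds a chain of cardinality at most $C_2m^{3/2}$, where $C_2$ does not depend on $z$. The cycle $z+z_r+w$ has cardinality at most $|z|-m/2$. Put $C_1=2^{3/2}C_2$. By induction, $z$ bounds a chain of cardinality at most
$$C_1(m/2)^{3/2}+C_1(|z|-m/2)^{3/2}\leq C_1|z|^{3/2},$$
as required.
\end{proof}

\begin{Thm}\label{manifold}
Let $M$ be a closed aspherical manifold of dimension $n\geq4$ with combable fundamental group $G$. Then $\overline{H}^1_{(p)}(G)=0$ for $1<p\leq2$, and
$$b_1^{(2)}(M)=b_{n-1}^{(2)}(M)=0 .$$
\end{Thm}
\begin{proof}
By Proposition \ref{filling} with $k=n-2$ and Lemma \ref{duality}, the complex $X$ satisfies condition $C_3$. So Theorem \ref{main} applies. The equality $b_{n-1}^{(2)}(M)=b_1^{(2)}(M)$ is Poincar\'e duality \cite[Theorem 1.35]{Luck}.
\end{proof}

\begin{Cor}\label{singer}
Let $M$ be a closed connected $4$-manifold that has a Riemannian metric of nonpositive sectional curvature, or a locally CAT(0) metric, or more generally is aspherical with combable fundamental group. Then $b_k^{(2)}(M)=0$ for $k\neq2$, and $\chi(M)=b_2^{(2)}(M)\geq0$. If $M$ is oriented, then $\chi(M)\geq|\sign(M)|$.
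\end{Cor}
\begin{proof}
In the first two cases the universal cover is CAT(0), so $M$ is aspherical and $G$ is combable. We have $b_0^{(2)}(M)=b_4^{(2)}(M)=0$ because $G$ is infinite, and $b_1^{(2)}(M)=b_3^{(2)}(M)=0$ by the theorem. The Euler characteristic is the alternating sum of the $L^2$-Betti numbers \cite[Theorem 1.35]{Luck}. The signature equals the $L^2$-signature, by \cite{Atiyah} for smooth manifolds and by \cite{LuckSchick} for topological ones, and the latter has absolute value at most $b_2^{(2)}(M)$.
\end{proof}

The inequality $\chi(M)\geq0$ was known for nonpositively curved Riemannian $4$-manifolds by Milnor's computation \cite{Chern}. Charney and Davis \cite{CD} studied the question for piecewise Euclidean metrics, and Davis and Okun \cite{DO} settled the cubical case in dimension four. The corollary gives it for all locally CAT(0) metrics. The stronger inequality $\chi\geq|\sign|$ is the one conjectured by Gromov and L\"uck for aspherical $4$-manifolds; see \cite{ADL}.

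\begin{Rem}
Combability was used only in Proposition \ref{filling} and the lemma before it. By Lemma \ref{duality}, the conclusions of Corollary \ref{singer} hold for every closed aspherical $4$-manifold for which there is $\theta<2$ such that each $2$-cycle $z$ modulo two in $X$ bounds a chain of cardinality $O(|z|^\theta)$. Our argument does not apply without such a bound, because Proposition \ref{sobolev} requires $p<d$.
\end{Rem}

We close with two examples concerning the hypotheses of Theorem \ref{main}. The fundamental group of a closed surface of genus at least two has one end and positive first $L^2$-Betti number, so (b) cannot be omitted. Next let $G$ be the fundamental group of a closed hyperbolic $3$-manifold. A $1$-cycle modulo two is a union of edge-disjoint loops, so the linear isoperimetric inequality and Lemma \ref{duality} give condition $C_d$ for every $d>1$. On the other hand $\overline{H}^1_{(p)}(G)\neq0$ for all $p>2$ \cite{Pansu}. Thus the bound $p\leq2$ in Theorem \ref{main} is sharp.

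\end{document}
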